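\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathsf{Wgt}}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\init}{\mathcal{I}_{\overline\Psi}}
\newcommand{\good}{\mathsf{Good}}
\newcommand{\tube}{\mathsf{Tube}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\ii}[2]{\llbracket #1,#2\rrbracket}
\newcommand{\dd}{\mathrm{d}}

\title[Bounded Brownian densities for polymer weight profiles]{Bounded Brownian densities and the sharp modulus of continuity for polymer weight profiles in Brownian last passage percolation}
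\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In scaled Brownian last passage percolation, an initial condition of at most linear growth gives rise to a polymer weight profile. Hammond showed that such profiles have a modulus of continuity of order $x^{1/2}(\log x^{-1})^{2/3}$, uniformly in the scaling parameter $n$ and the initial condition. We prove that, off an event of probability $Ce^{-cn^2}$, the increments of the profile on a compact interval have a \emph{bounded} density with respect to Brownian motion, with the same uniformity. The density is also bounded below on bounded sets of paths, and the exponent $n^2$ is optimal. The modulus of continuity is thus exactly $(2x\log x^{-1})^{1/2}$, and the associated random constant has a Gaussian tail. The bounds pass to the KPZ fixed point. For data of at most linear growth, they prove the conjecture that its Brownian density lies in every $L^p$, and extend it to $p=\infty$. The main tool is a new inequality: the likelihood that the profile equals a given path, divided by the probability that it lies below that path, increases with the initial condition.
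\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A growing interface in the Kardar--Parisi--Zhang (KPZ) universality class has, at time $n$, height fluctuations of order $n^{1/3}$ and a correlation length of order $n^{2/3}$. On shorter distances it should look like Brownian motion, however the growth was started. In last passage percolation (LPP), the scaled interface records the weight of a maximizing path, or polymer, as a function of the path's endpoint. The limit of this weight profile is the KPZ fixed point of Matetski, Quastel and Remenik~\cite{MQR}. Its best known cases are the Airy$_2$ process, for narrow wedge initial data, and the Airy$_1$ process, for flat data.

Hammond~\cite[Theorems 1.3 and 1.4]{ModCon} measured the regularity of weight profiles in Brownian LPP, for all initial data of at most linear growth. He found a modulus of continuity $x^{1/2}(\log x^{-1})^{2/3}$, valid down to scale $e^{-cn^{1/12}}$. The random constant in this modulus exceeds $r$ with probability $O\big(r^{-2}(\log r)^{4/3}+e^{-cn^{1/12}}\big)$. He anticipated that the logarithmic power should be one-half. A much stronger conclusion would be that \emph{every} Brownian estimate holds for the profile up to a constant factor, and this is what we prove.

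For the narrow wedge, the Brownian Gibbs property has led to results of this kind. Corwin and Hammond~\cite{CH} proved that Airy$_2$ increments are absolutely continuous with respect to Brownian motion. Building on~\cite{BrownianReg}, Calvert, Hammond and Hegde~\cite{CHH} placed the density in $L^p$ for all finite $p$, and gave a counterpart for finite $n$. Dauvergne~\cite{Dau} showed that the density of the parabolic Airy$_2$ process is bounded. Sharp modulus of continuity estimates for the underlying line ensembles are due to Wu~\cite{Wu}.

Less has been known for general data. In~\cite{Patch} and~\cite{CHH}, the profile is cut into a random number of pieces, each of which is compared with a Brownian law in $L^p$ for $p<3$. It was conjectured in~\cite[Conjecture 1.3]{Patch} that no cutting is needed and that every finite $p$ is allowed. Sarkar and Vir\'ag~\cite{SV} proved absolute continuity for the KPZ fixed point. This gives L\'evy's modulus almost surely in the limit, though without a tail bound. Tassopoulos and Sarkar~\cite{TS1} bounded the $L^p$ norms by $e^{O(n^2\log n)}$ for a system of $n$ reflected Brownian motions. They deduced in~\cite{TS2} that an event of Brownian probability $\e$ has probability $O\big(\exp\{-c(\log\e^{-1})^{r}\}\big)$ for the fixed point, for some $r\in(0,1)$. In~\cite{TS3} they proved mutual absolute continuity, and recorded the $L^p$ conjecture as open. The papers~\cite{SV,TS2,TS3} permit some superlinear initial data as well. We keep to the class of~\cite{ModCon,Patch}; superlinear growth can make the profile infinite when $n$ is finite.

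Our principal conclusions are these.
\begin{itemize}
\item Theorem~\ref{t.density} bounds the Brownian density of the profile by a constant, uniformly in $n$ and the initial condition. Theorem~\ref{t.limit} does the same for the KPZ fixed point.
\item Theorem~\ref{t.modcon} gives the modulus of continuity with logarithmic power one-half, on all scales, with a Gaussian tail.
\end{itemize}

\subsection{Brownian last passage percolation}
Let $B_k$, $k\in\Z$, be independent two-sided standard Brownian motions. For $n\geq1$ and $s\leq t$, the maximum energy across the $n+1$ lines $B_0,\dots,B_n$ is
\[
M(s,t)=\max_{s=z_0\leq z_1\leq\cdots\leq z_{n+1}=t}\ \sum_{k=0}^n\big(B_k(z_{k+1})-B_k(z_k)\big).
\]
Set $\sigma=2^{1/2}n^{1/3}$. The weight of the polymer from $(x,0)$ to $(y,1)$ is
\[
\W(x,y)=\sigma^{-1}\Big(M(\sigma^2x,\,n+\sigma^2y)-2n-\sigma^2(y-x)\Big)
\]
if $x\leq y+n^{1/3}/2$, and is $-\infty$ otherwise. The weight profile begun from $f$ is
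\[
h^f(y)=h_n^f(y)=\sup_{x\in\R}\big(f(x)+\W(x,y)\big).
\]
These quantities are called $\W_{n;(x,0)}^{(y,1)}$ and $\W_{n;(*:f,0)}^{(y,1)}$ in~\cite{ModCon}, from which we also take the next definition.

\begin{definition}
For $\overline\Psi=(\Psi_1,\Psi_2,\Psi_3)\in(0,\infty)^3$, the class $\init$ consists of the measurable $f:\R\to\R\cup\{-\infty\}$ with $f(x)\leq\Psi_1(1+|x|)$ for all $x$, and $f(x_0)>-\Psi_3$ for some $x_0\in[-\Psi_2,\Psi_2]$.
\end{definition}

\subsection{Main results}
Fix $d>0$ and put $I=[-d,d]$. Let $\mc C$ be the space of continuous functions on $I$ with the uniform norm, and let $\mc B$ be the law of standard Brownian motion on $I$ started from zero at $-d$.

\subsubsection{Brownian comparison for profiles from general initial data}

\begin{theorem}\label{t.density}
There are positive constants $C$, $c$ and $n_0$, depending only on $\overline\Psi$ and $d$, with the following property. For $n\geq n_0$ and $f\in\init$, there is an event $\good$, on which $h_n^f$ is continuous on $I$, such that:
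\begin{enumerate}
\item $\PP(\neg\,\good)\leq Ce^{-cn^2}$.
\item For every Borel set $A\subseteq\mc C$,
\[
\PP\big(h_n^f(\cdot)-h_n^f(-d)\in A,\ \good\big)\leq C\,\mc B(A).
\]
\item If $A\subseteq\{g:\|g\|_\infty\leq H\}$, the same probability is at least $c_H\,\mc B(A)$, where $c_H>0$ depends only on $H$, $\overline\Psi$ and $d$.
\end{enumerate}
\end{theorem}

The exceptional event is necessary, and the power $n^2$ is the right one. Let $f$ be zero at $0$ and at $n^{1/3}/2$, and $-\infty$ elsewhere. If $M(0,n)<n$, then $h_n^f$ jumps at $y=0$, where the second starting point becomes available. This happens when each of $B_0,\dots,B_n$ oscillates by less than $1/2$ on $[0,n]$, so it has probability at least $e^{-Cn^2}$. (The example also shows that the almost sure continuity stated in~\cite[Theorem 1.4(1)]{ModCon} needs such an exception.)

\subsubsection{The modulus of continuity}
Take $d=1$, and set
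\[
\mathrm{Mod}(g)=\sup_{\substack{y,z\in[-1,1]\\0<z-y\leq e^{-1}}}\frac{|g(z)-g(y)|}{(z-y)^{1/2}\big(\log(z-y)^{-1}\big)^{1/2}}.
\]

\begin{theorem}\label{t.modcon}
There is an absolute constant $r_0$ such that, in the setting of Theorem~\ref{t.density},
\[
\PP\big(\mathrm{Mod}(h_n^f)\geq r_0+r,\ \good\big)\leq Ce^{-r^2/2}\qquad\text{for all }r\geq0.
\]
Moreover, almost surely on $\good$,
\[
\lim_{\e\searrow0}\ \sup_{y,z\in[-1,1],\,|z-y|\leq\e}\frac{|h_n^f(z)-h_n^f(y)|}{(2\e\log\e^{-1})^{1/2}}=1.
\]
\end{theorem}

\subsubsection{Weak limits and the KPZ fixed point}
The KPZ fixed point begun from $\mathfrak h_0$ may be written as $\mathfrak h_t(y)=\sup_x\big(\mathfrak h_0(x)+\mathfrak L(x,0;y,t)\big)$, where $\mathfrak L$ is the directed landscape~\cite{DOV,NQR}.

\begin{theorem}\label{t.limit}
Let $X$ be either a subsequential limit in law of profiles $h_n^{f_n}$ on $I$, with $f_n\in\init$, or the process $2^{-1/2}\mathfrak h_t$ on $I$, with $t>0$ and $\mathfrak h_0\in\init$. The law of $X(\cdot)-X(-d)$ has a density with respect to $\mc B$. This density is at most $C$, and is at least $c_H>0$ on $\{\|g\|_\infty\leq H\}$. The constants depend only on $\overline\Psi$, $d$, $t$ and, for the latter, $H$. In particular, the conclusions of Theorem~\ref{t.modcon} hold for $X$ with no exceptional event.
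\end{theorem}

\subsubsection{Monotonicity in the initial condition}
The next result drives the others. Let $\mc C^*=\{g\in\mc C:\min g>-n^{2/3}/2\}$. Write $\mu^f$ for the measure $\PP(h^f|_I\in\cdot)$ on $\mc C^*$, and put
\[
\Phi^f(g)=\PP(h^f\leq g\text{ on }I),\qquad\Phi^f_<(g)=\PP(h^f<g\text{ on }I).
\]

\begin{theorem}\label{t.mono}
Let $\Lambda>0$ and $n\geq n_0(\Lambda,d)$. Let $f\not\equiv-\infty$ and $\bar f$ be measurable, with $f(x)\leq\bar f(x)\leq\Lambda(1+|x|)$ for all $x$. Then, as measures on $\mc C^*$,
\[
\Phi_<^{\bar f}(g)\,\mu^f(\dd g)\ \leq\ \Phi^f(g)\,\mu^{\bar f}(\dd g).
\]
\end{theorem}

Informally, $\mu^f(\dd g)/\Phi^f(g)$, which is a reverse hazard rate for the entire path, increases with $f$.

\subsection{The road map}
We apply Theorem~\ref{t.mono} with a Brownian initial condition $\bar f$ lying above $f$. Brownian data is stationary, and the averaged measure $\mu^{\bar f}$ can be computed by time reversal. Stationary data has often been used to bound increments, as in~\cite{CP}. Theorem~\ref{t.mono} allows it to bound densities.

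The difficulty is that $\Phi_<^{\bar f}(g)$ is very small when $g$ descends to a depth $m\gg1$. Time reversal produces a similar small factor in $\mu^{\bar f}$. If $\bar f$ is chosen well from $k$ candidates, the two factors cancel up to $e^{O(m^3/k)}$. For large $k$, this loss is outweighed by $\Phi^f(g)\leq Ce^{-cm^3}$.

Section~\ref{s.basics} gathers the inputs. Section~\ref{s.particles} proves a discrete form of Theorem~\ref{t.mono}, and Section~\ref{s.control} proves tail estimates. The last three sections prove, in turn, Theorem~\ref{t.mono}; Theorem~\ref{t.density}; and Theorems~\ref{t.modcon} and~\ref{t.limit}.

\section{The basics: notation, one-point tails and stationarity}\label{s.basics}

\subsection{Notation and symmetries}
We write $V(x)=1+|x|$ and $\ii ab=[a,b]\cap\Z$. Translating and rotating the environment shows that $\W(x+z,y+z)$ and $\W(-y,-x)$ have the same law as $\W(x,y)$, as processes in $(x,y)$.

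The unscaled form of the initial condition $f$ is $F(s)=s+\sigma f(\sigma^{-2}s)$. Put $F_0=F$ and
\[
F_{k+1}(t)=\sup_{s\leq t}\big(F_k(s)+B_k(t)-B_k(s)\big),\qquad k\in\ii0n.
\]
Then $F_{n+1}(t)=\sup_{s\leq t}\big(F(s)+M(s,t)\big)$, and
\begin{equation}\label{e.unscaled}
h^f(y)=\sigma^{-1}\big(F_{n+1}(n+\sigma^2y)-2n-\sigma^2y\big).
\end{equation}

\subsection{The one-point lower tail}
Let $M_{N,t}$ be the maximum energy across $N$ lines over a duration $t$. Then $t^{-1/2}M_{N,t}$ is distributed as the top eigenvalue of an $N\times N$ GUE matrix~\cite{Bar,GTW}. By Ledoux and Rider~\cite[Theorems 1 and 4]{LR}, there is an absolute $C_0\geq1$ such that
\begin{align}
\PP\big(M_{N,t}\leq2\sqrt{Nt}\,(1-\e)\big)&\leq C_0e^{-N^2\e^3/C_0}&&\text{for }0<\e\leq1,\label{e.lrup}\\
\PP\big(M_{N,t}\leq2\sqrt{Nt}\,(1-\e)\big)&\geq C_0^{-1}e^{-C_0N^2\e^3}&&\text{for }0<\e\leq C_0^{-1}.\label{e.lrlow}
\end{align}

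\subsection{Stationarity and time reversal}\label{s.burke}
We use the Brownian Burke theorem~\cite{HW,OY}, applied to each line in turn. Suppose that $F$ is a two-sided standard Brownian motion with drift $\beta>0$, independent of the environment, and put $\hat B_k=B_k+F_k-F_{k+1}$. Then:
\begin{enumerate}
\item[(a)] the increments of $F_{n+1},\hat B_0,\dots,\hat B_n$ are those of independent two-sided standard Brownian motions, the first with drift $\beta$ and the others with no drift;
\item[(b)] for given $t$, the variables $F_{k+1}(t)-F_k(t)$, $k\in\ii0n$, are independent exponentials of rate $\beta$.
\end{enumerate}

Let $\mc M$ be the $\sigma$-finite law of $s+B$, where $s$ has Lebesgue measure on $\R$ and $B$ is two-sided standard Brownian motion. Its restriction $\mc M_I$ to $I$ is the image of $\mathrm{Leb}\otimes\mc B$ under $(s,g)\mapsto s+g$. For $G:\R\to\R$, define
\[
\overleftarrow G(x)=\inf_{y\in\R}\big(G(y)-\W(x,y)\big).
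\]

\begin{lemma}\label{l.reverse}
For measurable $\Upsilon\geq0$,
\[
\int\E\,\Upsilon(f,h^f)\,\mc M(\dd f)=\int\E\,\Upsilon(\overleftarrow G,G)\,\mc M(\dd G).
\]
\end{lemma}

\begin{proof}
Here $F$ has drift one. Let $S(t)=\sup_{s\leq t}(F_k-B_k)(s)$. Then $\hat B_k=F_k-S$ and $F_{k+1}-\hat B_k=2S-(F_k-B_k)$. Since $F_k-B_k$ is continuous and tends to $+\infty$, the infimum of the last function over $[s,\infty)$ is $S(s)$. Hence
\[
F_k(s)=\inf_{t\geq s}\big(F_{k+1}(t)-\hat B_k(t)+\hat B_k(s)\big).
\]
Iterating and scaling gives $f(x)=\inf_y\big(h^f(y)-\widehat\W(x,y)\big)$, where $\widehat\W$ is the weight in the environment $\hat B$. By (a), $\widehat\W$ is a copy of $\W$ independent of the Brownian motion $h^f-h^f(0)$. Finally, $h^f(0)-f(0)$ does not depend on $f(0)$. So $h^f(0)$ has Lebesgue measure given all the increments.
\end{proof}

\section{Pushing particles, their determinants, and a key inequality}\label{s.particles}

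Let $\Z^m_\geq$ be the set of $x\in\Z^m$ with $x_1\geq\cdots\geq x_m$. Define $\pi:\Z^m\to\Z^m_\geq$ by $(\pi x)_i=\max_{k\geq i}x_k$. Fix $N\geq2$, integers $1\leq a\leq b$, and $x^0\in\Z^N_\geq$. Given a \emph{floor} $c=(c_1,\dots,c_b)\in\Z^b$, consider the Markov chain
\[
X(0)=x^0,\qquad X(t)=\pi\big(X(t-1)+\xi(t)\big)\vee c_t.
\]
Here the $\xi(t)$ are independent and uniform on $\{0,1\}^N$, and the maximum with $c_t$ is taken in each coordinate. This is LPP across $N$ random walks, with initial condition $c$ and profile $X_1$. Fix $g:\ii ab\to\Z$ and set
\[
\rho(c)=\PP\big(X_1=g\text{ on }\ii ab\big),\qquad\Phi(c)=\PP\big(X_1<g\text{ on }\ii ab\big).
\]

\begin{proposition}\label{p.key}
If $c\leq\bar c$ in every coordinate, then $\rho(c)\Phi(\bar c)\leq\rho(\bar c)\Phi(c)$.
\end{proposition}

We will write $\rho$ and $\Phi$ as determinants that differ in one column. Raising one entry of the floor is a rank one perturbation. A Pl\"ucker relation then factors the difference of the two sides into two determinants whose signs we can find.

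\subsection{Determinant identities}
For $H:\Z\to\R$, let $\nabla H(z)=H(z)-H(z-1)$. For a list $H=(H_1,\dots,H_m)$ and $x\in\Z^m$, set
\[
D[H](x)=\det\big(\nabla^{i-1}H_j(x_i)\big)_{i,j=1}^m.
\]
Determinants of this type appear in the transition kernels of Sch\"utz~\cite{Sch}, Warren~\cite{War}, and Dieker and Warren~\cite{DW}. We use three linear operators, which act on lists entry by entry:
\begin{itemize}
\item $\sS H(z)=\tfrac12\big(H(z)+H(z+1)\big)$;
\item $\sC_rH(z)=\one_{z<r}H(z)$;
\item $\sF^m_rH$ is the function that equals $H$ on $\{z>r-m\}$ and is a polynomial of degree less than $m$ on $\{z\leq r\}$.
\end{itemize}
The definition of $\sF^m_r$ gives
\begin{equation}\label{e.floor}
\nabla^m\sF_r^mH(z)=\one_{z>r}\nabla^mH(z),\qquad\nabla\sF^m_r=\sF_r^{m-1}\nabla.
\end{equation}
We write $\delta_r$ for the indicator function of $\{r\}$.

\begin{lemma}\label{l.det}
Let $H$ be a list of $m$ functions.
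\begin{enumerate}
\item If $x\in\Z^m$ has $x_i\geq x_k-1$ whenever $i<k$, then $D[H](x)=D[H](\pi x)$.
\end{enumerate}
In the remaining parts, $x\in\Z^m_\geq$.
\begin{enumerate}\setcounter{enumi}{1}
\item $D[\sS H](x)=\E\,D[H]\big(\pi(x+\xi)\big)$, where $\xi$ is uniform on $\{0,1\}^m$.
\item $D[\sC_rH](x)=\one_{x_1<r}D[H](x)$.
\item $D[\sF_r^mH](x)=D[H](x\vee r)$.
\item $D[\sF_r^{m-1}H](x)=\one_{x_m>r}D[H](x)$.
\end{enumerate}
Now let $H$ instead be a list of $m-1$ functions that vanish on $\{z\geq r\}$.
\begin{enumerate}\setcounter{enumi}{5}
\item $D[\delta_r,H](x)=\one_{x_1=r}D[\nabla H](x_2,\dots,x_m)$.
\item For $r'\in\{r-1,r\}$, $\one_{x_1=r'}D[\sS\delta_r,\sS H](x)=\tfrac12D[\delta_{r'},\sC_{r'}\sS H](x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Replace $x_i$ by $(\pi x)_i$ for $i=m-1,\dots,1$ in turn. A change is needed only if $x_i+1=(\pi x)_{i+1}$, and it is then achieved by adding row $i+1$ to row $i$.

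(2) Linearity in each row gives $D[\sS H](x)=\E\,D[H](x+\xi)$. Now use (1).

(3) If $x_1\geq r$, the first row vanishes. Otherwise no entry changes.

(4) Rows with $x_i\geq r$ do not change. If $x_i=r-l$ with $l>0$, expand $(1-\nabla)^l$. This shows that row $i$ equals $\nabla^{i-1}H(r)$ plus a linear combination of the rows $\nabla^{k-1}H(r)$ with $i<k\leq m$. Rows of this second kind form a final block, so the two matrices differ by unitriangular row operations.

(5) If $x_m\leq r$, the last row vanishes by~\eqref{e.floor}. Otherwise no entry changes.

(6) The first row vanishes if $x_1>r$, and the first column vanishes if $x_1<r$. If $x_1=r$, the first row is $(1,0,\dots,0)$.

(7) By (3), the left-hand side equals
\[
D[\sC_{r'+1}\sS\delta_r,\sC_{r'+1}\sS H](x)-D[\sC_{r'}\sS\delta_r,\sC_{r'}\sS H](x).
\]
Note that $\sS\delta_r=\frac12(\delta_{r-1}+\delta_r)$, and that $\sS H$ vanishes on $\{z\geq r\}$. If $r'=r$, the two lists differ only in their first entry, and they do so by $\frac12\delta_r$. If $r'=r-1$, the second determinant vanishes. The first is $\frac12D[\delta_{r'},\sS H](x)$, in which column operations replace $\sS H$ by $\sC_{r'}\sS H$.
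\end{proof}

\subsection{Formulas for $\rho$ and $\Phi$, and two signs}
In this subsection we assume that
\begin{equation}\label{e.assume}
c_t<g(t)\text{ for }t\in\ii ab,\qquad g(t)-g(t-1)\in\{0,1\}\text{ for }t\in\ii{a+1}b.
\end{equation}
Write $\sF_r=\sF_r^N$. Let $\sC^{(t)}$ be $\sC_{g(t)}$ if $t\geq a$, and the identity if $t<a$. For $j\in\ii1N$, consider the polynomial $\psi_j(z)=\binom{z-g(b)}{j-1}$. Then $D[\psi_1,\dots,\psi_N]\equiv1$, and $\psi_2,\dots,\psi_N$ vanish at $g(b)$. Define, backwards in time,
\[
K_j^b=\sC^{(b)}\psi_j,\qquad K_j^{t-1}=\sC^{(t-1)}\sS\sF_{c_t}K_j^t\qquad(j\in\ii1N).
\]
Define one further function by
\[
K_0^t=2^{t-b}\delta_{g(t)}\quad(t\geq a),\qquad K_0^{t-1}=\sS\sF_{c_t}K_0^t\quad(t\leq a).
\]
We abbreviate $K_*^t=(K_2^t,\dots,K_N^t)$.

For $t\geq a$, the assumption $c_t<g(t)$ implies that $\sF_{c_t}$ fixes $\delta_{g(t)}$, and that $\sF_{c_t}K_j^t$ vanishes on $\{z\geq g(t)\}$ when $j\geq1$. Let $J$ be any set of $N-1$ indices in $\ii1N$, and let $K_J^t$ be the corresponding list. Lemma~\ref{l.det}(2), (4) and (7) give
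\begin{equation}\label{e.onestep}
D[K_0^{t-1},K_J^{t-1}](x)=\one_{x_1=g(t-1)}\,\E\big[D[K_0^t,K_J^t](X(t))\,\big|\,X(t-1)=x\big],
\end{equation}
where the indicator is omitted if $t\leq a$. For $x\in\Z^N_\geq$ and $t\in\ii0b$, we then have
\begin{align}
D[K_1^t,K_*^t](x)&=\PP\big(X_1<g\text{ on }\ii{a\vee t}b\,\big|\,X(t)=x\big),\label{e.phi}\\
D[K_0^t,K_*^t](x)&=\PP\big(X_1=g\text{ on }\ii{a\vee t}b\,\big|\,X(t)=x\big).\label{e.rho}
\end{align}
Indeed, \eqref{e.phi} follows from Lemma~\ref{l.det}(2)--(4). When $t=b$, the left-hand side of~\eqref{e.rho} is $D[\sC_{g(b)+1}\psi](x)-D[\sC_{g(b)}\psi](x)=\one_{x_1=g(b)}$. Earlier times follow from~\eqref{e.onestep}.

\begin{lemma}\label{l.sign}
For each $t\in\ii0b$,
\begin{enumerate}
\item $(-1)^ND[K_0^t,K_1^t,K_*^t]\geq0$ on $\Z^{N+1}_\geq$;
\item $(-1)^{N-1}D[K_*^t]\geq0$ on $\Z^{N-1}_\geq$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) First let $t\geq a$, and write $K=(K_1^t,K_*^t)$. By Lemma~\ref{l.det}(6), we must show that
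\[
(-1)^ND[\nabla K](x)=(-\nabla_{x_1})\cdots(-\nabla_{x_N})D[K](x)\geq0\qquad\text{for }x\in\Z^N_\geq.
\]
The differences involve the points $x'\in x-\{0,1\}^N$, at which $D[K](x')=D[K](\pi x')$ by Lemma~\ref{l.det}(1). Start the chain from $\pi x'$ at time $t$. It is built from maxima and additions, so $X_1(s)=L_0(s)\vee\max_i(x_i'+L_i(s))$ for random variables $L_i(s)$ that do not depend on $x'$. Thus, by~\eqref{e.phi},
\[
D[K](x')=\PP\big(E,\ x_i'<Z_i\text{ for all }i\big),
\]
where the event $E$ and the random integers $Z_i$ do not depend on $x'$. The mixed difference is therefore $\PP(E,\ Z_i=x_i\text{ for all }i)\geq0$. The sign passes to times $t<a$ by Lemma~\ref{l.det}(2) and (5), used with $m=N+1$.

(2) We claim that $D[\nabla K_*^t](y)\geq0$ for $y\in\Z^{N-1}_\geq$. Let $t\geq a$. If $y_1>g(t)$, the first row vanishes. Otherwise, apply Lemma~\ref{l.det}(6) and~\eqref{e.rho} at $x=(g(t),y)$. The claim passes to $t<a$ by the identity $\nabla\sS\sF_r^N=\sS\sF_r^{N-1}\nabla$ and Lemma~\ref{l.det}(2) and (4), used with $m=N-1$.

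It remains to observe that, for $x\in\Z^{N-1}_\geq$,
\[
\sum_{y\in\Z^{N-1}_\geq:\ y_i>x_i\ \forall i}D[\nabla K_*^t](y)=(-1)^{N-1}D[K_*^t](x).
\]
To see this, sum over $y_{N-1},\dots,y_1$ in that order. For $i\geq2$, summing row $i$ over $x_i<y_i\leq y_{i-1}$ gives $\nabla^{i-1}K_*^t(y_{i-1})-\nabla^{i-1}K_*^t(x_i)$, whose first term repeats row $i-1$. The first row sums to $-K_*^t(x_1)$, because $K_*^t(z)=0$ for large $z$.
\end{proof}

\subsection{Deriving Proposition~\ref{p.key}}
We may suppose that $\rho(c)$ and $\Phi(\bar c)$ are positive. Then~\eqref{e.assume} holds, and $\Phi$ is positive, for every floor between $c$ and $\bar c$. It is therefore enough to prove the inequality when both floors satisfy~\eqref{e.assume} and differ only at one time $\tau$, with $c_\tau=r$ and $\bar c_\tau=r+1$. Bars will mark objects defined from $\bar c$. The functions $K_j:=K_j^\tau$ are the same for the two floors.

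Let $\chi$ be the function that vanishes on $\{z\geq r-N+2\}$ and has $\nabla^{N-1}\chi(z)=\one_{z\leq r}$. By~\eqref{e.floor},
\begin{equation}\label{e.rankone}
\sF_{r+1}H=\sF_rH+\nabla^NH(r+1)\,\chi,\qquad\sF_r\chi=\chi.
\end{equation}
Put $\mathsf U=(\sS\sF_{c_1}\sC^{(1)})\cdots(\sS\sF_{c_{\tau-1}}\sC^{(\tau-1)})\sS$. Define column vectors in $\R^N$, and scalars, by
\[
k_j=\big(\nabla^{i-1}K_j^0(x_i^0)\big)_{i},\qquad e=\big(\nabla^{i-1}\mathsf U\chi(x_i^0)\big)_i,\qquad\alpha_j=\nabla^NK_j(r+1).
\]
Then $\Phi(c)=\det(k_1,k_*)$ and $\rho(c)=\det(k_0,k_*)$, where $k_*=(k_2,\dots,k_N)$. Moreover,
\[
\bar k_j=k_j+\alpha_je\qquad\text{for }j\in\ii0N.
\]
If $j\geq1$ or $\tau\leq a$, this follows from $K_j^0=\mathsf U\sF_rK_j$ and~\eqref{e.rankone}. If $j=0$ and $\tau>a$, then $\bar k_0=k_0$, while $\alpha_0=0$ because $g(\tau)>r+1$.

In $\R^{N+1}$, let $\hat k_j=(k_j,\alpha_j)$, $p=(0,1)$ and $q=(-e,1)$. Write $[u,v]=\det(u,\hat k_2,\dots,\hat k_N,v)$. For $j\in\{0,1\}$, we have $[\hat k_j,p]=\det(k_j,k_*)$ and $[\hat k_j,q]=\det(\bar k_j,\bar k_*)$. The three-term Pl\"ucker relation
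\[
[\hat k_1,p][\hat k_0,q]-[\hat k_1,q][\hat k_0,p]=[\hat k_1,\hat k_0][p,q]
\]
thus reads
\begin{equation}\label{e.plucker}
\Phi(c)\rho(\bar c)-\Phi(\bar c)\rho(c)=(-1)^N\det\begin{pmatrix}\bar k_0&\cdots&\bar k_N\\\alpha_0&\cdots&\alpha_N\end{pmatrix}\cdot\det(e,k_*).
\end{equation}

The first determinant on the right equals
\[
\E\Big[D[K_0,K_1,K_*]\big(\bar X(\tau),r+1\big)\,;\ \bar X_1=g\text{ on }\ii a{\tau-1}\Big].
\]
To check this, expand both determinants along their common last row $(\alpha_j)$. If $\tau\leq a$, the minors agree by Lemma~\ref{l.det}(2) and (4). If $\tau>a$, then $\alpha_0=0$, and the other minors agree by~\eqref{e.onestep}. Since $(\bar X(\tau),r+1)\in\Z^{N+1}_\geq$, Lemma~\ref{l.sign}(1) shows that $(-1)^N$ times this determinant is non-negative.

For the second determinant, $\sF_r\chi=\chi$ and Lemma~\ref{l.det}(2)--(4) give
\[
\det(e,k_*)=\E\Big[D[\chi,K_*](X(\tau))\,;\ X_1<g\text{ on }\ii a{\tau-1}\Big].
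\]
At a point $x\in\Z^N_\geq$ with $x_N\geq r$, the column belonging to $\chi$ is $(0,\dots,0,\one_{x_N=r})$. Hence
\[
D[\chi,K_*](x)=(-1)^{N-1}\one_{x_N=r}\,D[K_*](x_1,\dots,x_{N-1})\geq0
\]
by Lemma~\ref{l.sign}(2). So~\eqref{e.plucker} is non-negative.\qed

\section{Collective control on polymer weights}\label{s.control}

\subsection{The upper tail}
For $K\geq1$, set $Z_K=\sup_{x\in\R,\,y\in I}\big(\W(x,y)+K|x|\big)$.

\begin{lemma}\label{l.upper}
There is $A=A(d)>0$ such that $\E\,e^{KZ_K}\leq e^{AK^3}$ whenever $1\leq K\leq\sigma/14$.
\end{lemma}

\begin{proof}
We begin with the Brownian form of an identity of Rains~\cite{Rains}; the change of measure proof is that of Emrah, Janjigian and Sepp\"al\"ainen~\cite{EJS}. Let $B$ be a two-sided Brownian motion independent of the environment. Let $h_{\alpha,\alpha'}$ be the profile begun from the data equal to $B(x)+\alpha x$ for $x\leq0$ and to $B(x)+\alpha'x$ for $x\geq0$. Suppose that $\alpha\geq\alpha'$ and that $\gamma:=|\alpha|\vee|\alpha'|\leq\sigma/2$. The unscaled drifts are $\beta=1+\alpha/\sigma$ and $\beta'=1+\alpha'/\sigma$.

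Change the drift of $F$ on $[0,n]$ from $\beta'$ to $\beta$, and write $\E_\beta$ for the resulting expectation. By the Cameron--Martin formula and property (b) of Section~\ref{s.burke},
\[
\E\,e^{(\beta-\beta')F_{n+1}(n)}=e^{(\beta^2-\beta'^2)n/2}\,\E_\beta\,e^{(\beta-\beta')(F_{n+1}(n)-F(n))}=e^{(\beta^2-\beta'^2)n/2}(\beta/\beta')^{n+1}.
\]
By~\eqref{e.unscaled} and $\sigma^3=2^{3/2}n$, it follows that
\[
\log\E\,e^{(\alpha-\alpha')h_{\alpha,\alpha'}(0)}=\int_{\beta'}^\beta\frac{1+n(z-1)^2}{z}\,\dd z\leq2+2\gamma^3.
\]
Take $\alpha=\pm4K$. Splitting by the sign of the starting point, we see that $h_{\alpha,\alpha}(0)$ is at most $h_{\alpha+3K,\alpha}(0)\vee h_{\alpha,\alpha-3K}(0)$. Hence $\E\,e^{3Kh_{\alpha,\alpha}(0)}\leq2e^{2+2(7K)^3}$.

By property (a), $h_{\pm4K,\pm4K}(y)=h_{\pm4K,\pm4K}(0)+B_\pm(y)\pm4Ky$ for standard Brownian motions $B_\pm$. Now use the bound $\W(x,y)\leq h_{\alpha,\alpha}(y)-B(x)-\alpha x$, giving $\alpha$ the sign of $x$. It yields
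\[
Z_K\leq4Kd+\max_\pm\Big(h_{\pm4K,\pm4K}(0)+\sup_IB_\pm+\sup_{x\geq0}\big(-B(\pm x)-3Kx\big)\Big).
\]
The last supremum is exponential of rate $6K$, and $\E\,e^{3K\sup_IB_\pm}\leq4e^{9K^2d/2}$. H\"older's inequality with three equal exponents finishes the proof.
\end{proof}

Taking $K=\Lambda+1$, we see that, for $n\geq n_0(\Lambda)$, almost surely
\begin{equation}\label{e.decay}
\sup_{y\in I}\big(\Lambda V(x)+\W(x,y)\big)\to-\infty\qquad\text{as }|x|\to\infty.
\end{equation}

\subsection{The lower tail}
We will twice use the elementary bound
\begin{equation}\label{e.sqrt}
2\sqrt{Nt}\geq N+t-(t-N)^2/N.
\end{equation}

\begin{lemma}\label{l.lower}
There is an absolute $c_*>0$ such that, if $|x-y|\leq n^{1/3}/4$ and $0\leq r\leq n^{2/3}$, then
\[
\PP\big(\W(x,y)\leq-3(x-y)^2-r\big)\leq C_0e^{-c_*r^3}.
\]
Furthermore, $\sup_n\E\,e^{-K\W(0,0)}<\infty$ for each $K>0$.
\end{lemma}

\begin{proof}
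Let $t=n+\sigma^2(y-x)\in[n/2,3n/2]$. By~\eqref{e.sqrt}, the event forces the energy to be at most $2\sqrt{(n+1)t}-\sigma r$. Apply~\eqref{e.lrup}, in which $\e$ lies in $[\sigma r/(4n),1]$.

The first assertion bounds the contribution to $\E\,e^{-K\W(0,0)}$ from $\{\W(0,0)>-n^{2/3}\}$. The complementary event has probability at most $C_0e^{-c_*n^2}$. Also, $M(0,n)\geq B_0(n)-B_0(0)$ gives $\E\,e^{-2K\W(0,0)}\leq e^{O_K(n^{2/3})}$. The Cauchy--Schwarz inequality bounds the remaining contribution.
\end{proof}

We also need a lower bound on the probability that a whole square of weights is low. We connect the best polymer in the square to two fixed points, a device used for the upper tail in the proof of~\cite[Proposition 1.5]{ModCon}.

\begin{lemma}\label{l.low}
There are absolute $\kappa_0,C_*>0$ such that, for $1\leq r\leq\kappa_0n^{2/3}$,
\[
\PP\Big(\sup_{|x|,|y|\leq\sqrt r}\W(x,y)\leq-r\Big)\geq e^{-C_*r^3}.
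\]
\end{lemma}

\begin{proof}
Fix $\theta\in(0,1)$ so small that
\begin{equation}\label{e.theta}
2C_0e^{-\Delta^3/(10\theta C_0)}\leq\tfrac12C_0^{-1}e^{-400C_0\Delta^3}\qquad\text{for all }\Delta\geq1.
\end{equation}
Put $l=\lfloor\theta n\rfloor$, $n'=n+2l$ and $\Delta=6r/\theta$. If $\kappa_0$ is small enough, then $l\geq\theta n/2$, $\sigma^2\sqrt r\leq l/2$, $\sigma\Delta\leq l$ and $3\sigma\Delta/n'\leq C_0^{-1}$.

Let $Z$ be the supremum in the statement, and let $(x,y)$ be its lexicographically first maximizer. Let $Y_1$ be the maximum energy across the lines $\ii{-l}{-1}$ from time $-l$ to time $\sigma^2x$. Let $Y_2$ be the maximum energy across the lines $\ii{n+1}{n+l}$ from time $n+\sigma^2y$ to time $n+l$. The durations $t_1=l+\sigma^2x$ and $t_2=l-\sigma^2y$ lie in $[l/2,3l/2]$ and are independent of these lines. By~\eqref{e.sqrt}, $2\sqrt{lt_i}\geq l+t_i-\sigma\Delta$. So~\eqref{e.lrup}, with $\e\in[\sigma\Delta/(3l),1]$, gives
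\[
\PP\big(Y_i\leq l+t_i-2\sigma\Delta\big)\leq C_0e^{-\Delta^3/(10\theta C_0)}\qquad(i=1,2).
\]
Let $M'$ be the maximum energy across the lines $\ii{-l}{n+l}$ from time $-l$ to time $n+l$. If neither of the two displayed events occurs, and $Z>-r$, then
\[
M'\geq Y_1+Y_2+2n+\sigma^2(y-x)+\sigma Z>2n'-5\sigma\Delta.
\]
On the other hand, \eqref{e.lrlow} with $N=n'+1$, $t=n'$ and $\e=3\sigma\Delta/n'$ shows that
\[
\PP(M'\leq2n'-5\sigma\Delta)\geq C_0^{-1}e^{-400C_0\Delta^3}.
\]
By~\eqref{e.theta}, $\PP(Z\leq-r)$ is at least half of this right-hand side.
\end{proof}

\section{Monotonicity in the initial condition: proving Theorem~\ref{t.mono}}\label{s.mono}

The next lemma lets us approximate rough data. Put $\tilde h^f=h^f\vee(-n^{2/3}/2)$ and $f_\e(x)=\sup_z\big(f(z)-|x-z|/\e\big)$. If $-\infty\not\equiv f\leq\Lambda V$ and $\e<1/\Lambda$, then $f_\e$ is continuous and $f\leq f_\e\leq\Lambda V$.

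\begin{lemma}\label{l.cont}
Let $n\geq n_0(\Lambda,d)$ and $-\infty\not\equiv f\leq\Lambda V$. Almost surely, $\tilde h^f$ is continuous on $I$, and $\tilde h^{f_\e}\to\tilde h^f$ uniformly on $I$ as $\e\searrow0$.
\end{lemma}

\begin{proof}
The weight is continuous on $\{x\leq y+n^{1/3}/2\}$, and equals $-2^{-1/2}n^{2/3}$ on the boundary of this set. Extend it to a continuous function $\W^+$ on $\R\times I$, affine in $x$ with slope $-2\Lambda$ beyond the boundary. For large $n$, we have $\Lambda V(x)+\W^+(x,y)<-n^{2/3}/2$ in the new region. By~\eqref{e.decay}, for all $R$ beyond a random level that does not depend on $f$,
\[
\tilde h^f(y)=\sup_{|x|\leq R}\big(f(x)+\W^+(x,y)\big)\vee(-n^{2/3}/2).
\]
As $\W^+$ is uniformly continuous on compact sets, $\tilde h^f$ is continuous. The same formula for $f_\e$ is a supremum of $f(z)-|x-z|/\e+\W^+(x,y)$ over pairs $(x,z)$. Only pairs with $|x-z|=O(\e)$ can exceed $-n^{2/3}/2$. Thus $\tilde h^f\leq\tilde h^{f_\e}\leq\tilde h^f+o(1)$ uniformly on $I$.
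\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.mono}]
Let $h$ and $\bar h$ be the profiles on $I$ begun from $f$ and $\bar f$ in \emph{independent} environments. It suffices to show that
\begin{equation}\label{e.swap}
\E\big[\varphi(h)\,;\ \bar h<h\text{ on }I\big]\leq\E\big[\varphi(\bar h)\,;\ h\leq\bar h\text{ on }I\big]
\end{equation}
for bounded continuous $\varphi\geq0$ on $\mc C$ that vanish off $\mc C^*$. (We set $\varphi=0$ on discontinuous paths.) On $\mc C^2$, the left integrand is lower semicontinuous and the right integrand is upper semicontinuous. So~\eqref{e.swap} survives convergence in law of the pair $(h,\bar h)$.

Suppose first that $f$ and $\bar f$ are continuous, with unscaled forms $F$ and $\bar F$. Fix $T<n-\sigma^2d$. For large $l$, apply Proposition~\ref{p.key} with $N=n+1$ and
\[
c_t=\Big\lfloor\frac t2+\frac{\sqrt l}2F(T+t/l)\Big\rfloor,\qquad a=\lfloor l(n-\sigma^2d-T)\rfloor,\qquad b=\lfloor l(n+\sigma^2d-T)\rfloor.
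\]
Define $\bar c$ from $\bar F$ in the same way, and let every coordinate of $x^0$ be $c_1-1$. Interpolate $2l^{-1/2}(X_1(t)-t/2)$ linearly, map $[a,b]$ affinely onto $[n-\sigma^2d,n+\sigma^2d]$, and scale as in~\eqref{e.unscaled}. Summing the inequality of the proposition over $g$, against $\varphi$, gives~\eqref{e.swap} for the two resulting processes.

Now $X_1(t)$ is the maximum, over $s\in\ii1t$, of $c_s$ plus the last passage value across $N$ random walks from $s$ to $t$. Last passage values are continuous in the uniform norm of the lines. By Donsker's theorem, the interpolated process therefore converges in law as $l\to\infty$ to $\max_{T\leq s\leq\cdot}\big(F(s)+M(s,\cdot)\big)$. By~\eqref{e.decay}, this limit agrees with $F_{n+1}$ on the interval concerned once $T$ is negative enough. Letting $T\to-\infty$ proves~\eqref{e.swap} for continuous data.

Neither side of~\eqref{e.swap} changes if both profiles are truncated below at $-n^{2/3}/2$. For general data, apply~\eqref{e.swap} to $f_\e\leq\bar f_\e$ and use Lemma~\ref{l.cont}.
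\end{proof}

\section{Brownian comparison for general initial data: proving Theorem~\ref{t.density}}\label{s.density}

We take
\[
\good=\Big\{\inf_Ih^f>-\kappa n^{2/3}\Big\},
\]
where $\kappa=\kappa(d)\in(0,1/2)$ is chosen in Lemma~\ref{l.denom}. By Lemma~\ref{l.cont}, $h^f$ is continuous on $I$ on this event.

\subsection{A ladder of initial conditions}
Let $k\geq3$ be an integer, which will be fixed later in terms of $d$ alone. In this section, $C$ and the lower bound on $n$ may depend on $\overline\Psi$, $d$ and $k$. The constants $A$, $A_1$ and $A_2$ depend on $d$ only. Set
\[
f_j=(\Psi_1+4j)V\quad(j\in\ii0k),\qquad\Lambda=\Psi_1+4k.
\]
We sort paths by their depth. For an integer $m$ with $\Lambda^2\leq m\leq2\kappa n^{2/3}$, let
\[
\mc C_m=\Big\{g\in\mc C:\ \min g>-\kappa n^{2/3},\ \big\lceil\Lambda^2\vee(-\min g)\big\rceil=m\Big\}.
\]
For large $n$, these sets partition $\{\min g>-\kappa n^{2/3}\}$. With $A$ from Lemma~\ref{l.upper}, put $A_1=4A+6+d$ and $R=A_1\sqrt m$. For $g\in\mc C_m$, define
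\[
\phi_j(g)=\PP\big(f_j(x)+\W(x,y)\leq g(y)\text{ for all }|x|\leq R,\ y\in I\big).
\]
Note that $1\geq\phi_0\geq\cdots\geq\phi_k$.

\begin{lemma}\label{l.denom}
There are $\kappa\in(0,1/2)$ and $A_2>0$, depending only on $d$, such that, for $g\in\mc C_m$ and $j\in\ii0k$,
\[
\Phi^{f_j}(g)\geq\tfrac12\phi_j(g),\qquad\phi_k(g)\geq e^{-A_2m^3}.
\]
\end{lemma}

\begin{proof}
Choose $\kappa$ so that $m\leq2\kappa n^{2/3}$ implies $2\sqrt m\leq\sigma/14$ and $R^2\leq\kappa_0n^{2/3}$. By Lemma~\ref{l.upper} and Markov's inequality, $Z_{2\sqrt m}\leq4(A+1)m$ with probability at least one-half. Since $\Lambda\leq\sqrt m$, on this event we have, for $|x|\geq R$ and $y\in I$,
\[
f_j(x)+\W(x,y)\leq4(A+1)m+\sqrt m-\sqrt m\,R\leq-m\leq g(y).
\]
The event that $f_j(x)+\W(x,y)\leq g(y)$ for all such $x$ and $y$ is decreasing in the increments of the environment. So is the event that defines $\phi_j$. Harris' inequality, applied to the increments on dyadic grids and passed to the limit, gives the first bound.

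On $[-R,R]$ we have $f_k\leq(1+A_1)m$, and $(2+A_1)m\leq R^2$. Thus $\phi_k(g)$ is at least the probability that $\W\leq-R^2$ on $[-R,R]^2$. Lemma~\ref{l.low} gives the second bound, with $A_2=C_*A_1^6$.
\end{proof}

\subsection{Brownian data between consecutive rungs}
Let $B$ be a two-sided Brownian motion and let $\zeta$ be uniform on $[0,1]$, independent of each other and of the environment. The event $\tube=\{|B|\leq V\text{ on }\R\}$ has probability at least $1-4e^{-2}>1/3$. For $j\in\ii0{k-1}$, put
\[
\lambda=\lambda_j=\Psi_1+4j+1,\qquad\bar f_j=\lambda V+\zeta+B.
\]
On $\tube$, every $f\in\init$ satisfies
\begin{equation}\label{e.sandwich}
f\leq f_j\leq\bar f_j\leq f_{j+1}-1.
\end{equation}
For $g\in\mc C$, write $U=U(g)=\max\{g(-d),g(d),0\}$.

\begin{lemma}\label{l.numer}
As measures on $\mc C_m$,
\[
\PP\big(h^{\bar f_j}|_I\in\dd g,\ \tube\big)\leq Ce^{Cm-U}\phi_j(g)^{1-2/k}\,\mc M_I(\dd g).
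\]
\end{lemma}

\begin{proof}
\emph{Step 1: time reversal.} For $L\geq R$, let $\bar f^L(x)=\lambda(1+|x|\wedge L)+\zeta+B(x)$. On $\tube$, this function lies in
\[
\mc S=\big\{w:\ w\geq f_j\text{ on }[-R,R],\ w\leq\Lambda V\text{ on }\R\big\}.
\]
By~\eqref{e.decay}, on $\tube$ we also have $h^{\bar f^L}=h^{\bar f_j}$ on $I$ for all large $L$. By Fatou's lemma, it is enough to bound $\PP(h^{\bar f^L}|_I\in\dd g,\ \bar f^L\in\mc S)$ uniformly in $L$.

The law of $\bar f^L$ has density
\[
\Theta(w)=\one_{w(0)\in[\lambda,\lambda+1]}\,e^{\lambda(w(L)+w(-L)-2w(0))-\lambda^2L}\leq e^{\lambda(w(L)+w(-L))-\lambda^2L}
\]
with respect to $\mc M$. By Lemma~\ref{l.reverse}, the measure that we must bound has density
\[
\mc N(g)=\E\big[\Theta(\overleftarrow G)\,;\ \overleftarrow G\in\mc S\big]
\]
with respect to $\mc M_I$. Here $G=g$ on $I$, and $G(\pm(d+t))=g(\pm d)+B^\pm(t)$ for $t\geq0$, where $B^+$ and $B^-$ are Brownian motions independent of each other and of the environment.

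\emph{Step 2: moving the drift to $G$.} By definition, $\overleftarrow G(\pm L)\leq G(\pm L)-\W(\pm L,\pm L)$. Let $\tilde\PP$ be the law under which $B^+$ and $B^-$ have drift $\lambda$ on $[0,L-d]$, with the environment unchanged. The Cameron--Martin formula gives
\[
\mc N(g)\leq e^{2\Lambda U}\,\tilde\E\Big[e^{-\lambda(\W(L,L)+\W(-L,-L))}\,;\ E_1\cap E_2\Big].
\]
Here $E_1$ is the event that defines $\phi_j(g)$, which is implied by $\overleftarrow G\geq f_j$ on $[-R,R]$, and $E_2=\{\overleftarrow G\leq\Lambda V\text{ on }\R\}$. The drift raises $G$, so $\tilde\PP(E_2)\leq\PP(E_2)$. The exponential inside the expectation has $L^k$ norm at most $C$, by Lemma~\ref{l.lower}, translation invariance and the Cauchy--Schwarz inequality. H\"older's inequality now yields
\begin{equation}\label{e.holder}
\mc N(g)\leq Ce^{2\Lambda U}\,\PP(E_2)^{1/k}\,\phi_j(g)^{1-2/k}.
\end{equation}

\emph{Step 3: a high endpoint makes $E_2$ unlikely.} Let $K=4k(2\Lambda+1)$. We claim that
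\begin{equation}\label{e.etwo}
\PP(E_2)\leq Ce^{Km-KU/4}.
\end{equation}
Together with~\eqref{e.holder}, this proves the lemma.

The claim is trivial if $U=0$. Suppose that $U=g(d)>0$; the case $U=g(-d)$ is its mirror image. Put $r=U/(2K)$ and $x_1=d+r$. Let
\[
Z=\sup_{y\in\R}\big(\W(x_1,y)+K|y-x_1|\big),\qquad Y=\max_\pm\,\sup_{t\geq0}\big(-B^\pm(t)-Kt\big).
\]
By the symmetries of $\W$, the variable $Z$ is stochastically at most $Z_K$. It is independent of $Y$, which is the larger of two exponentials of rate $2K$. So $\E\,e^{K(Z+Y)}\leq C$.

If $y\leq d$, then $G(y)+K|y-x_1|\geq-m-Y+Kr$. If $y=d+t$ with $t\geq0$, then $|y-x_1|\geq t-r$, and so $G(y)+K|y-x_1|\geq U-Y-Kr$. Since $Kr=U/2$, it follows that
\[
\overleftarrow G(x_1)\geq U/2-m-Y-Z.
\]
On $E_2$, however, $\overleftarrow G(x_1)\leq\Lambda(1+d+r)\leq\Lambda(1+d)+U/4$. Thus $E_2$ implies that $Z+Y\geq U/4-m-\Lambda(1+d)$. Markov's inequality gives~\eqref{e.etwo}.
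\end{proof}

\subsection{Deriving Theorem~\ref{t.density}}
Let $f\in\init$, and fix $x_0\in[-\Psi_2,\Psi_2]$ with $f(x_0)>-\Psi_3$.

\begin{proof}[Proof of (1)]
Cover $I$ by $O(n^{2/3})$ intervals $[y_i,y_i+\sigma^{-2}]$ with $y_i\in I$. By Lemma~\ref{l.lower}, each bound $\W(x_0,y_i)>-\kappa n^{2/3}/2$ fails with probability at most $Ce^{-cn^2}$. The same is true of the event that $B_n$ oscillates by at most $\kappa n/4$ on the corresponding unscaled interval, which has length one. For $t'\geq t$, we have $M(s,t')\geq M(s,t)+B_n(t')-B_n(t)$. So, for large $n$, all these events together imply $\good$. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of (2)]
Apply Theorem~\ref{t.mono} to $f$ and to each realization of $\bar f_j$ in $\tube$, and then average. By~\eqref{e.sandwich} and Lemma~\ref{l.denom}, we have $\Phi_<^{\bar f_j}\geq\Phi^{f_{j+1}}\geq\phi_{j+1}/2$ on $\mc C_m$. Lemma~\ref{l.numer} then shows that, on $\mc C_m$ and for every $j\in\ii0{k-1}$,
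\[
\tfrac16\,\phi_{j+1}(g)\,\mu^f(\dd g)\leq\Phi^f(g)\cdot Ce^{Cm-U}\phi_j(g)^{1-2/k}\,\mc M_I(\dd g).
\]
The product of the $k$ ratios $\phi_j(g)/\phi_{j+1}(g)$ is at most $1/\phi_k(g)$. So, for each $g$, one of these ratios is at most $\phi_k(g)^{-1/k}$. For that $j$,
\[
\phi_j(g)^{1-2/k}/\phi_{j+1}(g)\leq\phi_k(g)^{-3/k}\leq e^{3A_2m^3/k}.
\]
We split $\mc C_m$ according to the least such $j$, and use that index on each part.

Next let $y^*$ minimize $g$. By Lemma~\ref{l.lower},
\[
\Phi^f(g)\leq\PP\big(\W(x_0,y^*)\leq\min g+\Psi_3\big)\leq Ce^{-c_*m^3/8}.
\]
Indeed, once $m$ exceeds a constant, $\min g\leq1-m$ and the lemma applies with $r=m/2$. Smaller values of $m$ are absorbed in $C$.

Now fix $k\geq3\vee(48A_2/c_*)$. This is legitimate because $A_2$ and $c_*$ do not depend on $k$. On $\mc C_m$ we obtain
\[
\mu^f(\dd g)\leq Ce^{-c_*m^3/16+Cm-U}\,\mc M_I(\dd g)\leq C'e^{-m-U}\,\mc M_I(\dd g).
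\]
Since $m+U\geq|\min g|$, we conclude that
\[
\PP\big(h^f|_I\in\dd g,\ \good\big)\leq C'e^{-|\min g|}\,\mc M_I(\dd g).
\]
The probability in (2) is therefore at most
\[
C'\int_A\int_\R e^{-|s+\min g|}\,\dd s\,\mc B(\dd g)=2C'\,\mc B(A).\qedhere
\]
\end{proof}

\begin{proof}[Proof of (3)]
This time $f$ is the higher initial condition. Let $\underline f$ equal $-\Psi_3$ at $x_0$ and $-\infty$ elsewhere, and write $\mc L_1=h^{\underline f}\leq h^f$. This narrow wedge profile is the top curve of a Brownian Gibbs ensemble~\cite[Proposition 3.2]{ModCon}. That is, there is a second curve $\mc L_2\leq\mc L_1$ with the following property. Given $\mc L_2$, and the values of $\mc L_1$ at the ends of an interval, $\mc L_1$ is a standard Brownian bridge on that interval conditioned to stay above $\mc L_2$. This law stochastically dominates the unconditioned bridge~\cite[Lemma 2.6]{CH}.

Put $I_i=[-d-i,d+i]$. By Lemma~\ref{l.upper}, used for the interval $I_2$, and Lemma~\ref{l.lower}, there is $H_0=H_0(\overline\Psi,d)>0$ such that
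\[
\PP\Big(\sup_{I_2}h^f\leq H_0,\ \mc L_1(\pm(d+2))\geq-H_0\Big)\geq\tfrac12.
\]
The same bound then holds with $\mc L_2$ in place of $h^f$. Stochastic domination on $I_2$ shows that, with probability at least some $c>0$, both $\sup_{I_2}\mc L_2\leq H_0$ and $\mc L_1(\pm(d+1))\geq H_0+1$ hold. By Lemma~\ref{l.upper} again, there is $H_1=H_1(\overline\Psi,d)$ such that
\[
E=\Big\{\sup_{I_1}\mc L_2\leq H_0,\ \mc L_1(\pm(d+1))\in[H_0+1,H_1]\Big\}
\]
has probability at least $c/2$.

Condition on $\mc L_2$ and on the values $z_\pm=\mc L_1(\pm(d+1))$. On $E$, the conditional law of $\mc L_1$ on $I_1$ is at least the free bridge law restricted to paths above $H_0$. On $\{\min g>H_0\}$, the marginal on $I$ of this restricted law has $\mc M_I$-density
\[
\frac{q(z_-,g(-d))\,q(g(d),z_+)}{p(z_-,z_+)}.
\]
Here $q$ is the unit time transition density of Brownian motion killed at $H_0$, and $p$ is the free transition density for time $2d+2$. This expression is at least a positive constant, depending on $H$, $\overline\Psi$ and $d$, on the set
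\[
\mc K=\{g:\ H_0+1\leq g\leq H_0+2+2H\}.
\]
On $\mc K$ we also have $\Phi_<^f\geq1/2$. Theorem~\ref{t.mono}, applied to $\underline f\leq f$, gives $\mu^f\geq\frac12\mu^{\underline f}\geq c_H\mc M_I$ on $\mc K$. Finally, if $\|g\|_\infty\leq H$, then $s+g\in\mc K$ for all $s\in[H_0+1+H,H_0+2+H]$. Integrating over these $s$ proves (3).
\end{proof}

\section{Moduli of continuity and weak limits: proving Theorems~\ref{t.modcon} and~\ref{t.limit}}

\begin{proof}[Proof of Theorem~\ref{t.modcon}]
Under $\mc B$, the limit in the theorem equals one almost surely, by L\'evy's theorem. In particular, $\mathrm{Mod}$ is almost surely finite. It is the supremum of a centred Gaussian family whose variances $1/\log(z-y)^{-1}$ are at most one. By the Borell--TIS inequality, its mean $r_0$ is finite and $\mc B(\mathrm{Mod}\geq r_0+r)\leq e^{-r^2/2}$. Both statements concern only increments, so they transfer to the profile by Theorem~\ref{t.density}(2).
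\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.limit}]
Parts (2) and (3) of Theorem~\ref{t.density} are inequalities between measures, with constants that do not depend on $n$ or $f_n$. They may be tested against non-negative bounded continuous functions. Since $\PP(\good)\to1$, they pass to any subsequential limit.

It remains to identify the KPZ fixed point as such a limit. The process $\mathfrak L(x,0;y,t)$ has the law of $t^{1/3}\mathfrak L(t^{-2/3}x,0;t^{-2/3}y,1)$. After changing $\overline\Psi$ and $d$, we may thus take $t=1$. By~\cite{DOV}, $2^{1/2}\W$ converges in law to $\mathfrak L(\cdot,0;\cdot,1)$, uniformly on compact sets. Let $f=2^{-1/2}\mathfrak h_0$. For each $R\geq\Psi_2$, the profile $h_n^f$ with starting points restricted to $[-R,R]$ then converges in law on $I$ to the similarly restricted $2^{-1/2}\mathfrak h_1$.

The variables $Z_{\Psi_1+1}$ have uniformly tight upper tails by Lemma~\ref{l.upper}, and this bound passes to the limit by Fatou's lemma. The variables $\inf_I\W(x_0,\cdot)$ are tight. So the probability that the restriction alters either process on $I$ tends to zero as $R\to\infty$, uniformly in large $n$. Hence $h_n^f$ converges in law to $2^{-1/2}\mathfrak h_1$.

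The last assertion of the theorem follows from the density bound as in the preceding proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} Yu.~Baryshnikov. GUEs and queues. \emph{Probab. Theory Related Fields} 119 (2001).

\bibitem{CHH} J.~Calvert, A.~Hammond and M.~Hegde. Brownian structure in the KPZ fixed point. \emph{Ast\'erisque} 441 (2023). arXiv:1912.00992.

\bibitem{CP} E.~Cator and L.~P.~R.~Pimentel. On the local fluctuations of last-passage percolation models. \emph{Stochastic Process. Appl.} 125 (2015).

\bibitem{CH} I.~Corwin and A.~Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195 (2014).

\bibitem{Dau} D.~Dauvergne. Wiener densities for the Airy line ensemble. arXiv:2302.00097.

\bibitem{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).

\bibitem{DW} A.~B.~Dieker and J.~Warren. Determinantal transition kernels for some interacting particles on the line. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 44 (2008).

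\bibitem{EJS} E.~Emrah, C.~Janjigian and T.~Sepp\"al\"ainen. Right-tail moderate deviations in the exponential last-passage percolation. arXiv:2004.04285.

\bibitem{GTW} J.~Gravner, C.~A.~Tracy and H.~Widom. Limit theorems for height fluctuations in a class of discrete space and time growth models. \emph{J. Stat. Phys.} 102 (2001).

\bibitem{BrownianReg} A.~Hammond. Brownian regularity for the Airy line ensemble, and multi-polymer watermelons in Brownian last passage percolation. \emph{Mem. Amer. Math. Soc.} 277 (2022). arXiv:1609.02971.

\bibitem{ModCon} A.~Hammond. Modulus of continuity of polymer weight profiles in Brownian last passage percolation. \emph{Ann. Probab.} 47 (2019). arXiv:1709.04115.

\bibitem{Patch} A.~Hammond. A patchwork quilt sewn from Brownian fabric: regularity of polymer weight profiles in Brownian last passage percolation. \emph{Forum Math. Pi} 7 (2019).

\bibitem{HW} J.~M.~Harrison and R.~J.~Williams. On the quasireversibility of a multiclass Brownian service station. \emph{Ann. Probab.} 18 (1990).

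\bibitem{LR} M.~Ledoux and B.~Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15 (2010), 1319--1343.

\bibitem{MQR} K.~Matetski, J.~Quastel and D.~Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021), 115--203.

\bibitem{NQR} M.~Nica, J.~Quastel and D.~Remenik. One-sided reflected Brownian motions and the KPZ fixed point. \emph{Forum Math. Sigma} 8 (2020), e63.

\bibitem{OY} N.~O'Connell and M.~Yor. Brownian analogues of Burke's theorem. \emph{Stochastic Process. Appl.} 96 (2001).

\bibitem{Rains} E.~M.~Rains. A mean identity for longest increasing subsequence problems. arXiv:math/0004082.

\bibitem{SV} S.~Sarkar and B.~Vir\'ag. Brownian absolute continuity of the KPZ fixed point with arbitrary initial condition. \emph{Ann. Probab.} 49 (2021). arXiv:2002.08496.

\bibitem{Sch} G.~M.~Sch\"utz. Exact solution of the master equation for the asymmetric exclusion process. \emph{J. Stat. Phys.} 88 (1997).

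\bibitem{TS1} P.~Tassopoulos and S.~Sarkar. Radon--Nikodym derivative of inhomogeneous Brownian last passage percolation. arXiv:2509.19414.

\bibitem{TS2} P.~Tassopoulos and S.~Sarkar. Quantitative Brownian regularity of the KPZ fixed point with arbitrary initial data. arXiv:2509.19415.

\bibitem{TS3} P.~Tassopoulos and S.~Sarkar. The KPZ fixed point and Brownian motion share the same null sets. arXiv:2604.03358.

\bibitem{War} J.~Warren. Dyson's Brownian motions, intertwining and interlacing. \emph{Electron. J. Probab.} 12 (2007).

\bibitem{Wu} X.~Wu. Applications of optimal transport to Dyson Brownian motions and beyond. arXiv:2412.17389.

\end{thebibliography}

\end{document}
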